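\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
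\DeclareMathOperator{\polylog}{polylog}

\begin{document}
\title{Arbitrary high-order, completely positive and trace preserving\\
product formulas for lattice Lindblad equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lindblad equations with local interactions describe open quantum systems on a
lattice. Their solution operators are completely positive and trace preserving.

Product formulas that compose local quantum channels inherit both properties.
However, the known ones stop at order two, because splitting methods of higher
order run backwards in time. We overcome this barrier by combining deferred
correction with Patankar-type weights. For every order $p$, we approximate a time
step $h$ on $n$ sites of $\Z^D$ by $D+1$ layers of local channels that share no
auxiliary system. The channels act on cubes of side $\poly(p)$, and the error in
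the diamond norm is at most $n(\poly(p)\,h)^{p+1}$. As a consequence, the evolution
up to time $t$ can be simulated to accuracy $\eps$ with $O(nt(nt/\eps)^{1/p})$
gates and $O(1)$ ancilla qubits in total. It can also be simulated with
$nt\polylog(nt/\eps)$ gates and $\polylog(nt/\eps)$ ancilla qubits in total.
\end{abstract}

\section{Introduction}

Dissipation in quantum many-body systems is commonly modelled by a
\textbf{Lindblad equation} \cite{lindblad} whose generator is a sum of $n$ local
terms. The exact flow is a quantum channel, that is, it is completely positive and
conserves the trace. A time discretization has to share these properties if it is
to run on a quantum computer \cite{kliesch} or to update a positive tensor network
\cite{werner}. It also has to consist of local operations.

For closed systems, local product formulas exist at every order $p$. They give
$O(nt(nt/\eps)^{1/p})$ gates without ancillas \cite{childssu}, and the block
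decomposition of Haah, Hastings, Kothari and Low gives $nt\polylog(nt/\eps)$ gates
\cite{hhkl}. Both constructions evolve backwards in time. For splitting methods of
order three or more this cannot be avoided \cite{sheng,suzuki}, and a backward
dissipative step is not a channel. Product formulas for Lindblad equations have
therefore been confined to order two, as is pointed out in \cite{yu,wang}. The best
gate count we know for implementing the flow with $O(1)$ ancillas is the
second order bound $\widetilde O((nt)^{3/2}\eps^{-1/2})$ of \cite{wang}. Series
methods \cite{clevewang,liwang} need polylogarithmically many ancillas, but their
cost is quadratic in $n$.

Recently, nearly linear gate counts were obtained by other means. They are proved
in \cite{yu,mizuta} for restricted kinds of dissipation and in
\cite{kitchen,trivedi,shen} for general lattice Lindbladians. As far as we know,
the general algorithms decompose the joint evolution of system and environment, so
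that overlapping blocks communicate through stored registers. For instance,
\cite{shen} uses polylogarithmically many auxiliary qubits per site. Such registers
can be recycled by sweeping across the lattice, but those along a cross-section
must be kept. To our knowledge, it has remained open whether the flow itself is a
short product of local channels to any order beyond two.

In this paper, we show that it is, and construct \textbf{completely positive, trace
preserving and local product formulas of arbitrary order}. In one dimension they
are two-layer brickwork circuits, like the even--odd Lie splitting, with longer and
corrected bricks. The size of the bricks is polynomial in the order. Hence we also
obtain a block decomposition in the manner of \cite{hhkl} that consists of channels
only. It attains the gate count $nt\polylog(nt/\eps)$ in every dimension with
polylogarithmically many ancillas for the whole lattice.

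Our starting point is an idea of \"Offner and Torlo \cite{ot} for
production--destruction systems. They raise the order by Deferred Correction (DeC)
\cite{dutt}, which creates negative coefficients. They then restore positivity by
multiplying nonnegative terms with weights close to one, following
\cite{patankar,burchard}. The weights respect conservation and do not affect the
order. We use the same strategy for the error made by cutting a lattice into blocks.

In section~\ref{sec:lindblad} we describe the equations and the schemes we are
looking for. Section~\ref{sec:dec} contains a low order splitting and two
correction sweeps, which give local factors with coefficients of both signs. The
core of the paper is section~\ref{sec:mp}, where we introduce the weights and prove
positivity, conservation and the error bound (Theorem~\ref{th:main}). In
section~\ref{sec:cost} we derive the gate counts. We close with the limitations of
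the method and some open questions.

\section{Lattice Lindblad Systems}\label{sec:lindblad}

Let $\Lambda\subset\Z^D$ be a set of $n$ sites, each carrying a finite-dimensional
Hilbert space. Distances are taken in the maximum norm. We consider
\begin{equation}\label{eq:model}
d_t\rho=\cL(\rho)=\sum_{a\in\Lambda}\big(G_a\rho+\rho G_a^\dagger+\cJ_a(\rho)\big),
\end{equation}
where
\[
\cJ_a(\rho)=\sum_r J_{a,r}\,\rho\,J_{a,r}^\dagger,\qquad
G_a=-iH_a-\tfrac12\sum_r J_{a,r}^\dagger J_{a,r},\qquad H_a=H_a^\dagger .
\]
The operators $H_a$ and $J_{a,r}$ act on the sites within distance one of $a$, and
$\|G_a\|\le1$, $\|\cJ_a\|_\diamond\le1$. Here $\|\cdot\|_\diamond$ is the diamond
norm, which is submultiplicative and equals one on channels. Every bounded model of
finite range takes this form after grouping sites and rescaling time. No
commutativity is assumed. The jumps $\cJ_a$ play the role of production terms, and
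the Hermitian parts of the $G_a$ that of destruction terms.

\begin{definition}
A linear map on operators is called \textbf{positive} in this paper if it is
completely positive, and \textbf{conservative} if it preserves the trace. A
\textbf{channel} has both properties. A \textbf{layer} of width $b$ is a tensor
product of channels that act on disjoint cubes of side at most $b$. A
\textbf{product formula of order $p$} is a composition $\Psi_h$ of layers, whose
number and width do not depend on $n$ or $h$, such that
$\|\Psi_h-e^{h\cL}\|_\diamond=O(nh^{p+1})$.
\end{definition}

The channels in this definition act on the lattice alone. Nothing is stored between
two of them, and they share no randomness.

\begin{ex}
The Lie and Strang splittings are product formulas of order one and two. A
splitting of order three contains a step of negative length \cite{sheng,suzuki}.
For a single qubit with $H=0$ and $J=|0\rangle\langle1|$, such a step gives
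\[
e^{-h\cL}(|1\rangle\langle1|)=e^{h}|1\rangle\langle1|+(1-e^{h})|0\rangle\langle0| ,
\]
which has a negative eigenvalue for every $h>0$.
\end{ex}

Write $\Ad(Z)\rho=Z\rho Z^\dagger$. For $S\subset\Lambda$, put
$G_S=\sum_{a\in S}G_a$ and
\begin{equation}\label{eq:y}
y_a^S(t)=h\,\Ad(e^{-thG_S})\,\cJ_a\,\Ad(e^{thG_S}),\qquad a\in S,\quad t\in[0,1].
\end{equation}
These maps are positive for $h\ge0$, since $\Ad(Z)$ is positive for every $Z$.
Variation of constants gives the jump expansion
\begin{equation}\label{eq:dyson}
e^{h\cL}=\Ad(e^{hG_\Lambda})\sum_{k\ge0}\sum_{\ba\in\Lambda^k}
\int_{0<t_1<\dots<t_k<1}y^\Lambda_{a_k}(t_k)\cdots y^\Lambda_{a_1}(t_1)\,d\bt ,
\end{equation}
which also underlies the positive schemes of \cite{caolu,liwang}.

From now on the order $p\ge1$ is fixed, and constants $c,C>0$ depend on $D$ only.
We write $A\equiv A'$ if two power series in $h$ agree up to and including degree
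$p$. The \emph{$r$-components} of a finite set are the classes obtained by linking
points at distance at most $r$. Terms of \eqref{eq:model} in different
$2$-components of $S$ act on disjoint sets of sites.

A family $(A_S)_{S\subset\Lambda}$ is \emph{regular} if it arises from one power
series in variables $(z_a)_{a\in\Lambda}$ by setting $z_a=h$ on $S$ and $z_a=0$
elsewhere. All families below are regular, as one sees by replacing $hG_a$,
$hG_a^\dagger$ and $h\cJ_a$ by $z_aG_a$, $z_aG_a^\dagger$ and $z_a\cJ_a$. We use the
following standard principle of cluster expansions.

\begin{lemma}\label{lem:small}
If two regular families satisfy $A_S\equiv A'_S$ whenever $|S|\le p$, then
$A_\Lambda\equiv A'_\Lambda$.
\end{lemma}
\begin{proof}
The monomials that involve exactly the variables in $X$ contribute
$\sum_{S\subset X}(-1)^{|X\setminus S|}A_S$ to $A_\Lambda$. For $|X|>p$ this
contribution is $O(h^{p+1})$.
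\end{proof}

\section{Deferred Correction Sweeps}\label{sec:dec}

We first work with the coefficients of \eqref{eq:dyson} only. Nothing in this
section depends on the Lindbladian.

A \emph{word} of length $k$ is a sequence $(\ba,\bt)=(x_1,\dots,x_k)$ of letters
$x_i=(a_i,t_i)\in\Z^D\times[0,1]$, with \emph{labels} $a_i$ and \emph{times} $t_i$.
It is \emph{ordered} if $t_1<\dots<t_k$. A \emph{series} is a bounded measurable real
function on the words of length $0,\dots,p$, and null sets of times are ignored.
Series are multiplied by
\[
(F'F)(x_1,\dots,x_k)=\sum_{i=0}^kF'(x_{i+1},\dots,x_k)\,F(x_1,\dots,x_i).
\]
The unit $1$ is the indicator of the empty word. The restriction $F|_X$ sets $F$ to
zero on the words with a label outside $X$. Restriction respects products. We
return to maps by
\begin{equation}\label{eq:Phi}
\Phi_S(F)=\sum_{k=0}^p\sum_{\ba\in S^k}\int_{[0,1]^k}F(\ba,\bt)\,
y^S_{a_k}(t_k)\cdots y^S_{a_1}(t_1)\,d\bt .
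\end{equation}
Since $y_a^S=O(h)$, we have $\Phi_S(F'F)\equiv\Phi_S(F')\Phi_S(F)$. If $F\ge0$, then
$\Phi_S(F)$ is positive.

For a set $W$ of letters, let $T[W]$ be the indicator of the ordered words with all
letters in $W$. Its inverse equals $(-1)^k$ on the words with letters in $W$ and
$t_1>\dots>t_k$, and vanishes on all others. We call the series $T[W]^{\pm1}$
\emph{elementary}. Their restrictions are again elementary. If all times in $W$
precede all times in $W'$, then
\begin{equation}\label{eq:cut}
T[W\cup W']=T[W']\,T[W].
\end{equation}
For functions $f\le g$ on $\Z^D$, let $T[f,g]=T[\{(a,t):f(a)\le t<g(a)\}]$. For
numbers $\alpha\le\beta$, let $U(\beta,\alpha)=T[\alpha,\beta]$ and
$U(\alpha,\beta)=U(\beta,\alpha)^{-1}$. Then
$U(\gamma,\beta)U(\beta,\alpha)=U(\gamma,\alpha)$ for all
$\alpha,\beta,\gamma\in[0,1]$, and \eqref{eq:dyson} becomes
\begin{equation}\label{eq:exact}
e^{h\cL}\equiv\Ad(e^{hG_\Lambda})\,\Phi_\Lambda(U(1,0)).
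\end{equation}

As in DeC, we divide the time step into $M$ subintervals. Here $M=D+1$, and the
nodes depend on the site. Let $K\ge1$ be an integer, to be fixed in
section~\ref{sec:mp}, and put
\begin{equation}\label{eq:param}
\ell=6Mp^2(4K)^{2M},\qquad \eta=\frac{2p^2}{\ell},\qquad \mu_r=3\eta\,(4K)^r .
\end{equation}
Note that $\mu_{2M}=1/M$. We use the familiar cover of $\Z^D$ by $D+1$ shifted
grids. For $m=1,\dots,M$, grid $m$ consists of the hyperplanes
$\{x_i\in4\ell(m+M\Z)\}$, $i=1,\dots,D$. Its \emph{cells} are open cubes of side
$4M\ell$. Let $\delta_m(a)$ be the distance from $a$ to grid $m$, and set
\[
\Theta_0=0,\qquad
\Theta_m(a)=\max_{j\le m}\,\min\big\{1,(\delta_j(a)/\ell-1)_+\big\},\qquad
\theta_m=\Theta_m-\Theta_{m-1}.
\]
Each coordinate of $a$ is at distance less than $2\ell$ from at most one of the sets
$4\ell(m+M\Z)$. As $M>D$, some $\delta_m(a)$ is at least $2\ell$. Hence
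\begin{equation}\label{eq:geometry}
0=\Theta_0\le\dots\le\Theta_M=1,\qquad
|\Theta_m(a)-\Theta_m(a')|\le\frac{|a-a'|}{\ell},\qquad
\theta_m(a)>0\ \Rightarrow\ \delta_m(a)>\ell .
\end{equation}

The low order scheme assigns to layer $m$ the jumps between $\Theta_{m-1}$ and
$\Theta_m$. By \eqref{eq:geometry}, these jumps stay far from grid $m$, so the layer
falls apart into cells. By \eqref{eq:cut}, the scheme would be exact if the
$\Theta_m$ were constant. Their slopes create a defect. We add it to a layer only
where that layer is thick enough, namely on
\[
\Sigma_m=\{a:\theta_m(a)\ge2K\mu_{m-1}\},\qquad
\Sigma'_m=\{a:\theta_m(a)\ge2K\mu_{2M-m}\}\subset\Sigma_m ,
\]
and pass it on to the next layer elsewhere. One sweep goes forward through the
layers, and one goes back.

\medskip
\centerline{\textbf{DeC Algorithm}}
\begin{equation}\label{eq:dec}
\begin{aligned}
&F_m^{(0)}:=T[\Theta_{m-1},\Theta_m],\qquad Y_0:=1,\\
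&\text{for }m=1,\dots,M:\quad
Q_m:=(F_m^{(0)})^{-1}\,T[0,\Theta_m]\,Y_{m-1}^{-1},\quad
F_m^{(1)}:=F_m^{(0)}\,(Q_m|_{\Sigma_m}),\quad Y_m:=F_m^{(1)}Y_{m-1},\\
&Q'_M:=U(1,0)\,Y_M^{-1},\\
&\text{for }m=M,\dots,1:\quad
F_m^{(2)}:=(Q'_m|_{\Sigma'_m})\,F_m^{(1)},\quad
Q'_{m-1}:=(F_m^{(2)})^{-1}\,Q'_m\,F_m^{(1)} .
\end{aligned}
\end{equation}
All these series are finite products of elementary ones. Since
$Q'_mY_m=F_m^{(2)}Q'_{m-1}Y_{m-1}$, we have
\begin{equation}\label{eq:product}
U(1,0)=F_M^{(2)}\cdots F_1^{(2)}\,Q'_0 .
\end{equation}

\begin{ex}\label{ex:negative}
Let $D=1$, and consider a region where the first layer is thin and the second one
receives the whole defect. There, the corrected second layer is
$U(1,0)\,T[0,\Theta_1]^{-1}$. Its value on the word $((a,t_1),(a',t_2))$ is
\[
\one\{\Theta_1(a)\le t_1<t_2\}-\one\{\Theta_1(a')\le t_2<t_1<\Theta_1(a)\}.
\]
So the correction has destroyed positivity. However, the negative part lives on a
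tiny triangle next to a corner of a large positive one.
\end{ex}

The next lemma shows that this picture holds for all words. A series belongs to
$\cT(\alpha,\mu)$ if it is a product of elementary series whose letters have times in
$[\alpha-\mu,\alpha+\mu]$. This class is closed under products, inverses and
restrictions.

\begin{lemma}\label{lem:local}
There is an integer $\nu=\nu(D)$, independent of $K$ and $p$, with the following
property. Let $X\subset\Z^D$ be nonempty and of diameter at most $2p^2$. Let $a_0$ be
its lexicographically first point and $c_m=\Theta_m(a_0)$. After restriction to $X$:
\begin{enumerate}
\item $Q'_0=1$.
\item If $X\cap\Sigma_m=\emptyset$, then $F_m^{(2)}=F_m^{(0)}$.
\item If $X\cap\Sigma_m\ne\emptyset$, then $F_m^{(2)}=A^+\,U(c_m,c_{m-1})\,A^-$ with
$A^+\in\cT(c_m,\mu)$, $A^-\in\cT(c_{m-1},\mu)$ and $0<K\mu\le c_m-c_{m-1}$. Each of
$A^\pm$ has at most $\nu$ elementary factors.
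\end{enumerate}
\end{lemma}
\begin{proof}
All series in this proof are restricted to $X$. Put $\gamma_m=c_m-c_{m-1}$ and
$U_m=U(c_m,c_{m-1})$. On $X$ we have $|\Theta_m-c_m|\le\eta$ and
$|\theta_m-\gamma_m|\le2\eta$. Hence, for a set $\Sigma=\{\theta_m\ge2K\mu_r\}$,
\begin{equation}\label{eq:dichotomy}
X\cap\Sigma\ne\emptyset\ \Rightarrow\ \gamma_m\ge K\mu_r,\qquad\qquad
X\not\subset\Sigma\ \Rightarrow\ \gamma_m+\mu_r\le\mu_{r+1}.
\end{equation}

\emph{The low order scheme.} Let $c_m^-=(c_m-\eta)_+$ and
$A_m=T[c_m^-,\Theta_m]\,U(c_m^-,c_m)\in\cT(c_m,\eta)$. We claim that
\begin{equation}\label{eq:loworder}
T[0,\Theta_m]=A_m\,U(c_m,0),\qquad
F_m^{(0)}=A_mU_mC_m\quad\text{with }C_m\in\cT(c_{m-1},\mu_0).
\end{equation}
The first identity is \eqref{eq:cut}. If $\gamma_m\ge2\eta$, we cut $F_m^{(0)}$ at
the times $c_{m-1}+\eta$ and $c_m-\eta$. This gives the second identity with
$C_m=U(c_{m-1},c_{m-1}+\eta)\,T[\Theta_{m-1},c_{m-1}+\eta]$. If $\gamma_m<2\eta$, we
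take $C_m=U_m^{-1}A_m^{-1}F_m^{(0)}$, in which all times are within $3\eta=\mu_0$ of
$c_{m-1}$.

\emph{The forward sweep.} We show by induction that $Y_m=N_m\,U(c_m,0)$ with
$N_m\in\cT(c_m,\mu_m)$. We start from $N_0=1$. By \eqref{eq:loworder},
\[
Q_m=C_m^{-1}N_{m-1}^{-1}\in\cT(c_{m-1},\mu_{m-1}).
\]
Therefore
\[
F_m^{(1)}=A_mU_mA_m^-,\qquad A_m^-:=C_m\,(Q_m|_{\Sigma_m})\in\cT(c_{m-1},\mu_{m-1}).
\]
If $X\subset\Sigma_m$, then $Y_m=T[0,\Theta_m]$ and we take $N_m=A_m$. Otherwise
$N_m=A_mU_mA_m^-N_{m-1}U_m^{-1}$, which lies in $\cT(c_m,\mu_m)$ by
\eqref{eq:dichotomy}.

\emph{The backward sweep.} We show by downward induction that
$Q'_m\in\cT(c_m,\mu_{2M-m})$. This holds for $Q'_M=N_M^{-1}$. Given it for $m$, we
have
\[
F_m^{(2)}=A_m^+U_mA_m^-,\qquad A_m^+:=(Q'_m|_{\Sigma'_m})\,A_m\in\cT(c_m,\mu_{2M-m}).
\]
If $X\subset\Sigma'_m$, then $Q'_{m-1}=1$. Otherwise, by \eqref{eq:dichotomy}, all
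times in $(F_m^{(2)})^{-1}Q'_mF_m^{(1)}$ are within $\mu_{2M-m+1}$ of $c_{m-1}$.

\emph{Conclusion.} Some $m$ has $\gamma_m\ge1/M$. For this $m$ we have
$\theta_m\ge1/(2M)\ge2K\mu_{2M-m}$ on $X$, so $X\subset\Sigma'_m$ and $Q'_{m-1}=1$.
Moreover, $Q'_j=1$ implies $Q'_{j-1}=1$. This proves the first claim. The second is
clear from \eqref{eq:dec}.

For the third, take $A^\pm=A_m^\pm$. If $X$ meets $\Sigma'_m$, take
$\mu=\mu_{2M-m}$. If not, then $A_m^+=A_m$, and we take $\mu=\mu_{m-1}$. In both
cases \eqref{eq:dichotomy} gives $K\mu\le\gamma_m$. Finally, $A_m$ and $C_m$ have at
most four elementary factors. Each of the $2M$ steps multiplies a bounded number of
earlier series, their inverses and their restrictions. This gives $\nu$.
\end{proof}

\section{Modified Patankar Product Formula}\label{sec:mp}

The corrected layers are neither positive nor conservative. We repair both defects
with weights. The first set of weights rests on one observation: up to order $p$,
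the integrands in \eqref{eq:Phi} are polynomials in $\bt$. A small negative
contribution can thus be traded for a slight change in the weight of the positive
terms. We fix
\begin{equation}\label{eq:K}
K=4\cdot10^5\,\nu\,p^7,\qquad\text{so that}\qquad \ell\le Cp^{14D+16}.
\end{equation}

\begin{lemma}[Patankar weights]\label{lem:weights}
Let $0\le\alpha<\beta\le1$ and $0<K\mu\le\beta-\alpha$. Let $A^+\in\cT(\beta,\mu)$
and $A^-\in\cT(\alpha,\mu)$ have at most $\nu$ elementary factors each. For every
sequence $\ba$ of $k\le p$ labels there is a function $w$ on
$\Delta=\{\alpha<t_1<\dots<t_k<\beta\}$ such that $\frac12\le w\le\frac32$ and
\begin{equation}\label{eq:moments}
\int\big(A^+U(\beta,\alpha)A^-\big)(\ba,\bt)\,q(\bt)\,d\bt=\int_\Delta w(\bt)\,q(\bt)\,d\bt
\end{equation}
for all polynomials $q$ of total degree at most $p$.
\end{lemma}
\begin{proof}
We use the Legendre kernel. Let $I$ be an interval, let $\phi$ map $I$ affinely onto
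$[-1,1]$, and let $P_j$ be the Legendre polynomials. Put
\[
\cK_{I,N}(x,y)=|I|^{-1}\sum_{j=0}^N(2j+1)P_j(\phi(x))P_j(\phi(y)).
\]
Then $f(x)=\int_I\cK_{I,N}(x,y)f(y)\,dy$ for all real $x$ and all polynomials $f$ of
degree at most $N$. We have $|P_j|\le1$ on $[-1,1]$, and
$|P_j(z)|\le e^{j\operatorname{arcosh}|z|}\le e^{j\sqrt{2(|z|-1)}}$ for real $|z|\ge1$.
Hence
\begin{equation}\label{eq:kernel}
|\cK_{I,N}(x,y)|\le e^2(N+1)^2/|I|\qquad\text{if } y\in I,\ \dist(x,I)\le|I|/N^2 .
\end{equation}

After an affine change of the time variable, we may assume $\alpha=0$, $\beta=1$ and
$\mu\le1/K$. A word of length $i$ can be split into $\nu$ consecutive pieces in at
most $\nu^i$ ways, so $|A^\pm|\le\nu^i$ on such words. The left side of
\eqref{eq:moments} is a sum over pairs $(i,j)$ with $i+j\le k$. In the term $(i,j)$,
the first $i$ letters belong to $A^-$, the last $j$ belong to $A^+$, and the
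remaining times are ordered in $(0,1)$. The term $(0,0)$ is $\int_\Delta q$. We move
each other term into $\Delta$. Put $\kappa=1/(16p^2)$ and $\delta=\kappa/p$.

\emph{The middle times.} For $0\le s\le\frac12$, let $f(s)$ be the integral of $q$
over $s<t_{i+1}<\dots<t_{k-j}<1-s$, with the other times fixed. If there are no
middle times, let $f=q$. Then $f$ is a polynomial of degree at most $2p$, and the
term contains $f(0)$. We reproduce $f(0)$ from the interval $[\kappa,\frac12]$. This
replaces the middle integral by an integral over ordered times in
$(\kappa,1-\kappa)$ with density
\[
g_{ij}(\bt)=\int_\kappa^{1/2}\cK_{[\kappa,1/2],2p}(0,s)\,
\one\{s<t_l<1-s\text{ for }i<l\le k-j\}\,ds .
\]
By \eqref{eq:kernel}, $|g_{ij}|\le9e^2p^2$.

\emph{The outer times.} For the first $i$ times we use the coordinates $u_1=t_1$ and
$u_l=t_l-t_{l-1}$, which have Jacobian one. In each of them $q$ has degree at most
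$p$. On the support of $A^-$ we have $|u_l|\le2\mu\le\delta/p^2$. We reproduce each
coordinate from $[0,\delta]$. This replaces $A^-$ by the density
\begin{equation}\label{eq:b}
b_i^-(u)=\one\{u\in[0,\delta]^i\}\int A^-(a_1,\dots,a_i,\bt')
\prod_{l=1}^i\cK_{[0,\delta],p}(u'_l,u_l)\,d\bt' ,
\end{equation}
where $u'$ are the coordinates of $\bt'$. By \eqref{eq:kernel},
\[
|b_i^-|\le x^i,\qquad x:=2\mu\nu\cdot64e^2p^5 .
\]
The new times are ordered and lie in $[0,\kappa]$. In the same way, the coordinates
$1-t_k,\ t_k-t_{k-1},\dots$ replace $A^+$ by a density $b_j^+$ on ordered times in
$[1-\kappa,1]$, with $|b_j^+|\le x^j$.

Up to a null set, all new configurations lie in $\Delta$. Thus \eqref{eq:moments}
holds with
\begin{equation}\label{eq:w}
w=1+\sum_{(i,j)\ne(0,0)}b_i^-\,g_{ij}\,b_j^+ .
\end{equation}
Since $x\le\frac15$, we obtain
\[
|w-1|\le9e^2p^2\big((1-x)^{-2}-1\big)\le27e^2p^2x=3456\,e^4\nu p^7\mu\le\tfrac12 .
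\qedhere
\]
\end{proof}

We now define nonnegative series $\omega_m$. They vanish on words that are not
ordered, and equal one on the empty word. Consider an ordered word whose set of
labels $X$ has a single $2p$-component. Then $X$ has diameter at most $2p^2$, so
Lemma~\ref{lem:local} applies.
\begin{itemize}
\item If $X\cap\Sigma_m=\emptyset$, we put $\omega_m=F_m^{(0)}$ on this word.
\item Otherwise we put $\omega_m=w$ for times in $(c_{m-1},c_m)$, and $\omega_m=0$
for other times. Here $w$ is the weight \eqref{eq:w} for the factorization in
Lemma~\ref{lem:local}.
\end{itemize}
A general ordered word splits into subwords, one for each $2p$-component of its set
of labels. We let $\omega_m$ be the product of its values on these subwords. Then
$0\le\omega_m\le(3/2)^k$ on words of length $k$. Moreover, $\omega_m$ vanishes on
nonempty words all of whose labels satisfy $\theta_m=0$.

The second set of weights restores conservation. Let $\cF^*$ denote the dual of a
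map $\cF$, defined by $\tr(O\,\cF(\rho))=\tr(\cF^*(O)\rho)$. A \emph{brick} of layer
$m$ is the set of all $a\in\Lambda$ with $\delta_m(a)\ge2$ in one cell of grid $m$.
The terms of \eqref{eq:model} indexed by a brick act inside its cell.

\medskip
\centerline{\textbf{Modified Patankar Algorithm}}
\smallskip
\noindent For $S\subset\Lambda$, put $G_{m,S}=\sum_{a\in S}\Theta_m(a)G_a$ and
\begin{equation}\label{eq:scheme}
\begin{aligned}
&\cF_{m,S}:=\Phi_S(\omega_m),\qquad
P_{M,S}:=e^{hG_S^\dagger}e^{hG_S},\qquad P_{m-1,S}:=\cF_{m,S}^*(P_{m,S}),\\
&Z_{m,S}:=e^{hG_{m,S}}\big(e^{hG_{m,S}^\dagger}e^{hG_{m,S}}\big)^{-1/2}P_{m,S}^{1/2}
\qquad(m=0,\dots,M),\\
&\cE_{m,S}:=\Ad(Z_{m,S})\,\cF_{m,S}\,\Ad(Z_{m-1,S}^{-1})\qquad(m=1,\dots,M).
\end{aligned}
\end{equation}
One time step is
\begin{equation}\label{eq:step}
\Psi_h:=\cE_M\cdots\cE_1,\qquad \cE_m:=\prod_{B\text{ brick of layer }m}\cE_{m,B}.
\end{equation}

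All operators and maps in \eqref{eq:scheme} equal the identity at $h=0$, and roots
are defined by the binomial series. So they are convergent power series in $h$ for
every $S$. The scheme itself uses them only on bricks.

\begin{remark}
The pair $Z_{m,S}$, $Z_{m-1,S}^{-1}$ is an operator version of the quotient of
successive iterates in \cite{ot}. Normalizing a single positive map by an inverse
square root is a known device, see for example \cite{robin}. The point of
\eqref{eq:scheme} is that the normalizations cancel between consecutive layers. In
\cite{ot} each sweep gains one order. Here two sweeps remove the whole defect, and
the order is set by the number of moments in \eqref{eq:moments}.
\end{remark}

\subsection{Conservation and positivity}

\begin{theorem}\label{th:channel}
There is $h_0=c\,\ell^{-D}$ such that the following holds for every brick $B$ of
layer $m$. The map $\cE_{m,B}$ is holomorphic near the disc $|h|\le h_0$ and
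satisfies $\|\cE_{m,B}-\id\|_\diamond\le\frac12$ on it. For $0\le h\le h_0$ it is a
channel that acts inside the cell of $B$.
\end{theorem}
\begin{proof}
For complex $h$, we read $Z^\dagger$ in $\Ad(Z)$ as $Z(\bar h)^\dagger$, which is
holomorphic in $h$. Put $\sigma=|h|\,|B|$, so that $\sigma\le c(4M)^D$ on the disc.
By \eqref{eq:y}, $\|y_a^B(t)\|_\diamond\le|h|e^{4\sigma}$. Each $\omega_j$ is
supported on ordered words and bounded by $(3/2)^k$. Therefore
\[
\|\cF_{j,B}-\id\|_\diamond\le\exp\big(\tfrac32\sigma e^{4\sigma}\big)-1,\qquad j=1,\dots,M .
\]
The exponentials in \eqref{eq:scheme} are within $e^\sigma-1$ of the identity. The
remaining objects arise from these by a number of products, inverses and square
roots that depends only on $D$. For small $c$ they are all holomorphic and within
$C\sigma\le\frac12$ of the identity.

Let $0\le h\le h_0$. Then $\cF_{m,B}$ is positive because $\omega_m\ge0$, and hence
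$\cE_{m,B}$ is positive. The operators $P_{j,B}$ are Hermitian and close to the
identity. Also, $Z_{j,B}$ is a unitary times $P_{j,B}^{1/2}$, so
$Z_{j,B}^\dagger Z_{j,B}=P_{j,B}$. Dropping the index $B$, we get
\[
\cE_m^*(I)=(Z_{m-1}^{-1})^\dagger\,\cF_m^*(P_m)\,Z_{m-1}^{-1}
=(Z_{m-1}^{-1})^\dagger\,P_{m-1}\,Z_{m-1}^{-1}=I ,
\]
which is conservation. Only terms indexed by $B$ occur in the definition, so the
channel acts inside the cell.
\end{proof}

\subsection{Convergence order}

Three things remain to be shown:
\begin{enumerate}
\item the weights do not change the corrected layers up to order $p$;
\item up to order $p$, each normalized layer is the product of its bricks;
\item agreement of Taylor coefficients implies an error bound that is linear in $n$.
\end{enumerate}

\begin{lemma}[Consistency]\label{lem:consistency}
We have $\cE_{M,\Lambda}\cdots\cE_{1,\Lambda}\equiv e^{h\cL}$.
\end{lemma}
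\begin{proof}
We first prove that
\begin{equation}\label{eq:claims}
\Phi_S(Q'_0)\equiv\id,\qquad \Phi_S(\omega_m)\equiv\Phi_S(F_m^{(2)})
\end{equation}
for $|S|\le p$. The map $y_a^S(t)$ acts on the sites used by the $2$-component of $a$
in $S$. So maps from different $2$-components commute. Let $X_1,\dots,X_r\subset S$
be such that no $2$-component of $S$ meets two of them. A time-ordered exponential
of mutually commuting families factorizes. This gives
\begin{equation}\label{eq:factor}
\Phi_S(F|_{X_1\cup\dots\cup X_r})\equiv\prod_{i=1}^r\Phi_S(F|_{X_i})
\end{equation}
for $F=T[W]$. Factors with different $i$ commute, so \eqref{eq:factor} extends to
inverses and products, and hence to all series in \eqref{eq:dec}.

The $2$-components of $S$ have diameter less than $2p$. Taking them as the $X_i$ and
using Lemma~\ref{lem:local}, we obtain the first claim in \eqref{eq:claims}.

For the second, let $F^X=\sum_{X'\subset X}(-1)^{|X\setminus X'|}F|_{X'}$ be the part
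of $F$ on the words whose set of labels is exactly $X$. Let $X\subset S$ be nonempty
with $2p$-components $X_1,\dots,X_r$. No $2$-component of $S$ meets two of them.
Applying \eqref{eq:factor} to every $X'\subset X$ gives
\[
\Phi_S\big((F_m^{(2)})^X\big)\equiv\prod_i\Phi_S\big((F_m^{(2)})^{X_i}\big).
\]
The same relation holds for $\omega_m$. Indeed, an ordered word with label set $X$ is
obtained in exactly one way by merging ordered words with label sets $X_i$, the
weights multiply, and the corresponding maps commute.

It therefore suffices to compare the two series on a single $X_i$. If $X_i$ misses
$\Sigma_m$, they coincide there. Otherwise \eqref{eq:moments} applies, because the
Taylor polynomial of degree $p$ in $h$ of $y^S_{a_k}(t_k)\cdots y^S_{a_1}(t_1)$ has
total degree at most $p$ in $\bt$. Summing over $X$ proves the second claim.

By Lemma~\ref{lem:small}, \eqref{eq:claims} also holds for $S=\Lambda$. With
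\eqref{eq:exact} and \eqref{eq:product}, this yields
\[
\Ad(e^{hG_\Lambda})\,\cF_{M,\Lambda}\cdots\cF_{1,\Lambda}\equiv e^{h\cL}.
\]
Apply the dual of this relation to $I$. Since $e^{h\cL}$ is conservative, we get
$P_{0,\Lambda}\equiv I$, and so $Z_{0,\Lambda}=P_{0,\Lambda}^{1/2}\equiv I$. Moreover,
$Z_{M,\Lambda}=e^{hG_\Lambda}$ because $\Theta_M=1$. All other $Z_{m,\Lambda}$ cancel
in the product $\cE_{M,\Lambda}\cdots\cE_{1,\Lambda}$, which proves the lemma.
\end{proof}

\begin{lemma}[Locality]\label{lem:bricks}
For every $m$ we have $\cE_{m,\Lambda}\equiv\cE_m$.
\end{lemma}
\begin{proof}
We need two properties of \eqref{eq:scheme}.

First, let $S=S'\cup S''$ with $\dist(S',S'')>2p$. The two parts act on disjoint
sites, and merging words as above gives
$\cF_{j,S}\equiv\cF_{j,S'}\otimes\cF_{j,S''}$ for all $j$. The exponentials in
\eqref{eq:scheme} factorize as well. Duals, inverses and square roots respect tensor
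products and the relation $\equiv$. Hence $\cE_{m,S}\equiv\cE_{m,S'}\,\cE_{m,S''}$.

Second, let $\theta_m=0$ on $S$. Then $\cF_{m,S}=\id$, so $P_{m-1,S}=P_{m,S}$. Also
$G_{m-1,S}=G_{m,S}$. Thus $Z_{m-1,S}=Z_{m,S}$ and $\cE_{m,S}=\id$.

By Lemma~\ref{lem:small}, it suffices to show
$\cE_{m,S}\equiv\prod_B\cE_{m,S\cap B}$ for $|S|\le p$. Call a $2p$-component of $S$
active if it contains a point with $\theta_m>0$. At that point $\delta_m>\ell$, by
\eqref{eq:geometry}. The component has diameter at most $2p^2\le\ell-2$, so it lies
in a single brick. By the two properties, both sides are congruent to the product of
the maps $\cE_{m,S_i}$ over the active components $S_i$.
\end{proof}

For the last step we compare generators, as is done for Hamiltonian product formulas
in \cite{childssu}.

\begin{theorem}[Convergence]\label{th:main}
For every $D\ge1$ and $p\ge1$ there are a width $b\le Cp^{14D+16}$ and a step size
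$h_*=c\,b^{-D}$ with the following property. For every system \eqref{eq:model} and
every $0\le h\le h_*$, the map $\Psi_h$ in \eqref{eq:step} is a composition of $D+1$
layers of channels of width $b$, and
\[
\|\Psi_h-e^{h\cL}\|_\diamond\le n\,(h/h_*)^{p+1}.
\]
The constants $c$ and $C$ depend only on $D$.
\end{theorem}
\begin{proof}
Take $b=4M\ell$. The statement on the layers is Theorem~\ref{th:channel}. By the
same theorem, each brick map is invertible for $|h|\le h_0$, with inverse of norm at
most $2$. By Cauchy's estimate, its derivative has norm at most $1/h_0$ for
$|h|\le h_0/2$. The product rule gives
\[
\cM(h):=(\partial_h\Psi_h)\,\Psi_h^{-1}
=\sum_{m}\sum_{B}(\cE_M\cdots\cE_{m+1})\,
(\partial_h\cE_{m,B})\,\cE_{m,B}^{-1}\,(\cE_M\cdots\cE_{m+1})^{-1}.
\]
A cell meets at most $2^D$ cells of any other grid. In each summand, all but at most
$C$ bricks of the later layers therefore cancel against their inverses. There are at
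most $Mn$ nonempty bricks, so
\[
\|\cM(h)\|_\diamond\le Cn/h_0\qquad\text{for }|h|\le h_0/2 .
\]

Lemmas~\ref{lem:consistency} and \ref{lem:bricks} give $\Psi_h\equiv e^{h\cL}$, and
hence $\cM(h)=\cL+O(h^p)$. Cauchy's estimate bounds the Taylor coefficient of $\cM$
of degree $k\ge p$ by $Cnh_0^{-1}(2/h_0)^k$. It follows that
\[
\|\cM(s)-\cL\|_\diamond\le2Cnh_0^{-1}(2s/h_0)^p\qquad\text{for }0\le s\le h_0/4 .
\]
In Duhamel's formula
\[
\Psi_h-e^{h\cL}=\int_0^he^{(h-s)\cL}\,\big(\cM(s)-\cL\big)\,\Psi_s\,ds ,
\]
the two outer factors are channels and have norm one. So the error is at most
$Cn(2h/h_0)^{p+1}$ for $h\le h_0/4$. We may assume $C\ge1$, and we put
$h_*=h_0/(4C)$.
\end{proof}

There is no conflict with \cite{sheng,suzuki}, since our bricks are not exponentials
of partial sums of $\cL$.

\section{Complexity}\label{sec:cost}

Let $t\ge1$ and $0<\eps<\frac12$. Errors of channels add up under composition. So
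$N$ steps of length $h=t/N\le h_*$ give
\begin{equation}\label{eq:global}
\|\Psi_h^N-e^{t\cL}\|_\diamond\le Nn\,(h/h_*)^{p+1}.
\end{equation}

\subsection{Block decomposition}

\begin{corollary}\label{cor:blocks}
The channel $e^{t\cL}$ is within $\eps$, in the diamond norm, of a composition of
$t\polylog(nt/\eps)$ layers of channels of width $\polylog(nt/\eps)$.
\end{corollary}
\begin{proof}
Take $N=\lceil2t/h_*\rceil$. The bound \eqref{eq:global} is at most $Nn2^{-p-1}$.
Since $1/h_*$ is polynomial in $p$, it is below $\eps$ for some
$p=O(\log(nt/\eps))$.
\end{proof}

\subsection{Gates and ancillas}

Assume now that each site consists of $O(1)$ qubits and that each term has at most
$r_0=O(1)$ jump operators, given as explicit matrices. We count arbitrary two-qubit
gates and resets of ancillas. The next statement is proved in
appendix~\ref{sec:algorithm}.

\begin{proposition}\label{prop:brick}
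Let $B$ be a brick of layer $m$, let $0\le h\le h_*$ and $12h|B|r_0\le1$. Then
$\cE_{m,B}$ can be implemented to accuracy $\eps'$ in the diamond norm with
$\poly(p,\log(1/\eps'))$ gates and ancilla qubits.
\end{proposition}

\begin{theorem}\label{th:cost}
The channel $e^{t\cL}$ can be implemented to accuracy $\eps$ in the diamond norm
\begin{enumerate}
\item with $O(nt(nt/\eps)^{1/p})$ gates and $O(1)$ ancilla qubits in total, for every
fixed $p$;
\item with $nt\polylog(nt/\eps)$ gates and $\polylog(nt/\eps)$ ancilla qubits in
total.
\end{enumerate}
\end{theorem}
\begin{proof}
For fixed $p$, the bound \eqref{eq:global} is below $\eps$ for some
$N=O(t(nt/\eps)^{1/p})$. Each brick is a channel on $O(1)$ qubits. By Stinespring's
theorem, it is implemented exactly with $O(1)$ gates and ancillas.

For the second claim, we choose $p$ and $N$ as in Corollary~\ref{cor:blocks} with
accuracy $\eps/2$. We enlarge $N$ by a constant factor, and adjust $p$, so that
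Proposition~\ref{prop:brick} applies. We then use it with $\eps'=\eps/(2MnN)$.

In both cases the ancillas are discarded after each brick. So a single workspace can
be reset and used for all bricks in turn.
\end{proof}

If each brick has its own workspace, the bricks of a layer run in parallel. The
depths are then $O(t(nt/\eps)^{1/p})$ and $t\polylog(nt/\eps)$, respectively.

\section{Summary and Outlook}

We have constructed product formulas of every order for lattice Lindblad equations
out of local channels alone. The layers come from a splitting with site-dependent
subtimesteps and two correction sweeps. Following the strategy of \cite{ot}, weights
close to one then restore positivity and conservation at no loss of order. The
resulting algorithms have the gate counts of their Hamiltonian counterparts, up to
constants and the power of the logarithm, and need almost no memory beyond the
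system.

The results are asymptotic. The constants in \eqref{eq:param} and \eqref{eq:K} are
far too large for computations, and we have carried out no numerical experiments.
It would be useful to find the smallest bricks that give order three or four on a
chain, and the true growth of the width with $p$. We also do not know whether
formulas of this kind exist on graphs, such as expanders, that admit no slowly
varying functions as in \eqref{eq:geometry}.

\appendix
\section{Notation}

\begin{center}
\begin{tabular}{r|l}
Symbol & Meaning\\
\hline
$n$, $D$, $p$, $h$ & Number of sites, dimension, order, time step\\
$M$, $m$ & Number of layers $D+1$, index of a layer\\
$\Theta_m$, $\theta_m$ & Site-dependent subtimesteps and their lengths\\
$T[W]$, $U(\beta,\alpha)$ & Time-ordered series\\
$F_m^{(k)}$ & Layer $m$ after $k$ correction sweeps\\
$Q_m$, $Q'_m$ & Defects in the forward and the backward sweep\\
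$\omega_m$, $Z_{m,S}$ & Weights for positivity and for conservation\\
$\cE_{m,B}$, $\Psi_h$ & Channel on the brick $B$, one time step\\
$\equiv$ & Equality up to $O(h^{p+1})$
\end{tabular}
\end{center}

\section{Algorithm}\label{sec:algorithm}

We prove Proposition~\ref{prop:brick}. Here ``polynomial'' means polynomial in $p$
and $\log(1/\eps')$. Note that $|B|$ is polynomial.

\emph{Evaluating the weights.} The proof of Lemma~\ref{lem:local} lists the
elementary factors of $A^\pm$ explicitly. In each of them, the admissible times of a
label form an interval with endpoints in $\ell^{-1}\Z$. On a word of length $i$, the
series $A^\pm$ is a sum of at most $(i+1)^\nu$ signed products of indicators. Each
indicator involves one time or two consecutive times. The kernels in \eqref{eq:b}
also couple consecutive times only. So \eqref{eq:b} can be computed by integrating
out one time after another. The intermediate results are piecewise polynomials in
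one variable, with $O(p)$ pieces, degree $O(p^2)$ and rational coefficients of
polynomial length. Hence $\omega_j$ can be evaluated at rational times in polynomial
time.

\emph{Discretizing the times.} For fixed labels, \eqref{eq:w} shows that $\omega_j$
is $e^{\poly(p)}$-Lipschitz, apart from jumps across $\poly(p)$ hyperplanes of the
form $t_i=\text{const}$ or $t_i-t_{i'}=\text{const}$. We replace the integrals in all
$\cF_{j,B}$ by Riemann sums of mesh $1/N_t$. The error is at most $e^{\poly(p)}/N_t$.
Near the identity, the operations in \eqref{eq:scheme} are Lipschitz. So a polynomial
value of $\log N_t$ changes $\cE_{m,B}$ by at most $\eps'/2$. The discretized map is
still a channel, by the computation in Theorem~\ref{th:channel}. We use it from now
on.

\emph{Block encodings.} A circuit block-encodes an operator $A$ with normalization
$\lambda$ if, with specified ancillas prepared in and projected on $|0\rangle$, it
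acts as $A/\lambda$. We use the following results of \cite{gslw}.
\begin{enumerate}
\item Block encodings can be adjoined, multiplied and linearly combined. The
normalizations multiply in a product, and add with the moduli of the coefficients
in a linear combination.
\item Let a Hermitian $P$ with spectrum in $[\frac12,2]$ be encoded with
normalization $O(1)$. Then $P^{\pm1/2}$ can be encoded to accuracy $\epsilon$, with
normalization $O(1)$, using $O(\log(1/\epsilon))$ calls.
\item An isometry that is encoded with normalization $O(1)$ can be applied to
accuracy $\epsilon$ using $O(\log(1/\epsilon))$ calls.
\end{enumerate}
These constructions are robust: an error $\epsilon$ in the input encoding causes an
error $O(\sqrt\epsilon)$ per call. We nest them a number of times that depends only
on $D$, so polynomially many bits of accuracy suffice throughout.

Each $G_a$ and each $J_{a,r}$ is encoded with normalization one by $O(1)$ gates. For
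$|s|\le h$, the truncated Taylor series encodes $e^{sG_B}$ and $e^{sG_{j,B}}$ at
polynomial cost with normalization $2\ge e^{h|B|}$. The value of $s$ may be read from
a register. The discretized $\cF_{j,B}$ is obtained by applying
\[
V_j=\sum_{k\le p}\ \sum_{\ba,\mathbf r,\bt}
\big(\omega_j(\ba,\bt)(h/N_t)^k\big)^{1/2}\,|k,\ba,\mathbf r,\bt\rangle\otimes
e^{-ht_kG_B}J_{a_k,r_k}\,e^{h(t_k-t_{k-1})G_B}\cdots J_{a_1,r_1}\,e^{ht_1G_B}
\]
and discarding the first register. We encode $V_j$ in three steps.
\begin{enumerate}
\item Prepare $k$ with amplitudes proportional to $(6h|B|r_0)^{k/2}$, and prepare
$(\ba,\mathbf r,\bt)$ uniformly.
\item Compute $\omega_j$, rotate an ancilla to the amplitude
$(\omega_j\,(2/3)^k)^{1/2}$, and uncompute.
\item Apply the encodings of the $k$ jumps and the $k+1$ exponentials, controlled on
the first register.
\end{enumerate}
Since $6h|B|r_0\le\frac12$, this encodes $V_j$ with normalization at most $2\sqrt2$.

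Now $P_{j-1,B}=V_j^\dagger(I\otimes P_{j,B})V_j$, and the spectra of all operators
under a root in \eqref{eq:scheme} lie in $[\frac12,2]$. By the first two results,
all $P_{j,B}$ and $Z_{j,B}^{\pm1}$ are encoded with normalization $O(1)$ at
polynomial cost. The same then holds for
\[
(I\otimes Z_{m,B})\,V_m\,Z_{m-1,B}^{-1},
\]
which is a Stinespring isometry of $\cE_{m,B}$. We apply it by the third result and
discard all ancillas. \qed

\end{document}
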